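\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\MAX}{\mathrm{MAX}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cng}{cong}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\anc}{anc}

\title{A Cut-Matching Game for Multi-Commodity Flows:\\
$O(1/\eps)$-Approximation in Close-to-Linear Time}
\author{Claude}
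\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives a cut-matching game for arbitrary demands. We use it to approximate
the value of a concurrent $k$-commodity flow in an undirected graph within a factor
$O(1/\eps)$ in time $\tO((m+k)k^{\eps})$.

\medskip
The best factor previously known in time $(m+k)^{1+\eps}$ was $2^{\poly(1/\eps)}$. Our
trade-off also gives an $O(\log n/\log\log n)$-approximation in nearly linear time,
which is below the flow-cut gap. With an additional $n^{o(1)}$ factor in the time, the
ratio $O(1/\eps)$ extends to vertex capacities, cost budgets, non-concurrent flows,
and fractional multicuts.

\medskip
The cut player repeatedly merges the commodities into $k^{O(\eps)}$ classes, and the
matching player routes the merged instances. We show that the \emph{expected} answer of
the matching player routes the original demand with $O(1/\eps)$ hops and congestion
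$O(1/\eps)$. This flow is never written down, but its paths can be sampled. No expander
decomposition or recursion is needed, and the factor is optimal, up to a constant,
among reductions that merge commodities.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper extends the cut-matching game from expanders to arbitrary demands, and gives
a cut-strategy whose hop-length and congestion are both constant. The consequence is an
exponentially better trade-off between time and approximation for multi-commodity flows.

Sections~\ref{sec:games} and~\ref{sec:flows} review the two subjects. Readers who know
them can go to Section~\ref{sec:results}.

\subsection{Cut-Matching Games}\label{sec:games}

In the game of Khandekar, Rao and Vazirani~\cite{KRV}, one player proposes bisections
of a vertex set and the other answers each with a perfect matching across it. The first
player wants the union of the answers to expand. If the answers are computed by
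single-commodity flows in a graph $G$, then a short game certifies that $G$ can route a
demand with very many commodities.

\medskip\noindent\textbf{Prior Results for Expanders.}
The original strategy was improved in~\cite{KKOV,OSVV}, and
Spalding-Jamieson~\cite{SJ} recently matched the spectral lower bound of
Sherman~\cite{She09}. All of these strategies lose a factor that grows with $n$.

\medskip\noindent\textbf{Prior Results for Constant-Hop Expanders.}
Haeupler \textcircled{r} Huebotter \textcircled{r} Ghaffari~\cite{HHG} allow the cut
player $O(1/\eps)$ batches of $n^{O(\eps)}$ cuts. Their strategy produces a graph that
routes every unit-demand with $\poly(1/\eps)$ hops and congestion $n^{O(\eps)}$.
Chuzhoy~\cite{Chu} independently developed a related game. The cut player of~\cite{HHG}
needs a hop-constrained expander decomposition~\cite{HRG}, and the fast algorithm for
such decompositions in turn needs the game. Haeupler, Hershkowitz and Tan~\cite{HHT}
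resolve this by recursion, at a loss of $2^{\poly(1/\eps)}$ in length.

\subsection{Multi-Commodity Flows}\label{sec:flows}

A main application of the constant-hop game is the concurrent flow problem: route $k$
given demands in an undirected graph with $n$ vertices and $m$ edges so that the
congestion is as small as possible.

Sherman~\cite{She17} approximates the optimum within any constant larger than one in
time $\tO(mk)$. Time $m^{1+o(1)}k$ also suffices for directed graphs, costs, and vertex
capacities~\cite{CGS,HJLSW}. An explicit solution can have size $\Omega(mk)$, so faster
algorithms aim for the optimal \emph{value}. Hierarchical cut
decompositions~\cite{RST,Peng} approximate it within a polylogarithmic factor in nearly
linear time. Estimates based on cuts cannot go below the flow-cut gap of
$\Theta(\log n)$~\cite{LR}.

Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak~\cite{HHLRS} passed both barriers at
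once. They combine~\cite{HHG,HHT} with low-step emulators and boosting, and obtain a
$2^{\poly(1/\eps)}$-approximation in time $(m+k)^{1+\eps}$. To our knowledge this is
still the best bound. An exponential factor also appears in the recent multicut LP
solver of~\cite{ALLS}.

\subsection{Our Results}\label{sec:results}

To \emph{merge} a set of commodities is to forget which source belongs to which sink.
The set becomes a single commodity, and routing can only become easier. We show how to
find merged instances that are almost as hard to route as the original.

\smallskip
\textbf{Cut-Matching Game for Arbitrary Demands (informal, see
Theorem~\ref{thm:main}):}
For every $h$ there is a randomized cut-strategy with $2h$ iterations that presents
$O(h^2k^{1/h})$ merged instances, each with $O(h^2k^{1/h})$ commodities. However these
instances are routed, the expected routing supports the original demand with $4h-1$
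hops and congestion $5h$.

\smallskip
Answering with Sherman's algorithm gives the last two rows of the following table.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Source & Approximation of the value & Time\\
\hline\hline
\cite{She17} & $1+\gamma$ & $\tO(mk/\gamma)$\\
\cite{RST,Peng} & $\poly\log n$ & $\tO(m+k)$\\
\cite{HHLRS} & $2^{\poly(1/\eps)}$ & $(m+k)^{1+\eps}$\\
\hline
Theorem~\ref{thm:flow} & $O(1/\eps)$ & $\tO((m+k)k^{\eps})$\\
Theorem~\ref{thm:flow} & $O(1+\log k/\log\log n)$ & $\tO(m+k)$\\
\hline
\end{tabular}
\end{center}

The last row is, to our knowledge, the first $o(\log n)$-approximation in nearly linear
time.

\medskip\noindent\textbf{Extensions and Limitations.}
Theorem~\ref{thm:general} gives the factor $O(1/\eps)$ with vertex capacities and a cost
budget, for both concurrent and non-concurrent flows. It also outputs an explicit
fractional multicut. Theorem~\ref{thm:lower} shows that merging into $K$ classes must
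lose $\Omega(\log k/\log K)$. This is a lower bound for the reduction, and it does not
apply to all algorithms.

Our algorithms are randomized, and the flow itself is available only through a path
sampler. We do not build the data structure of~\cite{HHLRS}, which returns the combined
flow of any subset of commodities, and we make no claim about parallel depth. For
expanders, our game gives $O(1/\eps)$ hops in an \emph{expected} graph
(Corollary~\ref{cor:expander}). This certifies routability, but it does not replace the
sparse graph of~\cite{HHG} where that graph is needed explicitly.

\medskip\noindent\textbf{Origins of the Ideas.}
Playing a constant number of polynomially large batches is the idea of~\cite{HHG}. Our
measure of progress comes from the spanner algorithm of Baswana and Sen~\cite{BS}. The
rule for choosing labels is a form of correlated sampling~\cite{Bro,KT}, and congestion
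is controlled by the conservation law of the voter model~\cite{HL}. That a good merged
instance \emph{exists} follows by applying Matou\v{s}ek's embedding into
$\ell_\infty$~\cite{Mat} to an optimal dual metric. The difficulty is to find one without
knowing that metric. What is new here is the combination of these tools into a game that
is analyzed through its expected outcome.

\section{Preliminaries}

Throughout, $G=(V,E)$ is a connected undirected graph. The notation $\tO$ hides
polylogarithmic factors in $n$. ``With high probability'' means with probability
$1-n^{-c}$ for any desired constant $c$. Arithmetic has unit cost.

\subsection{Networks, Flows, and Demands}

\noindent\textbf{Networks.}
A \emph{general network} has the set of resources $R=V\cup E$, capacities $u_r\ge1$ and
costs $w_r\ge0$ for $r\in R$, and a budget $B\ge1$. A \emph{plain network} has $R=E$ and
$w=0$.

\medskip\noindent\textbf{Flows.}
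A \emph{flow} $F$ gives non-negative weights to finitely many walks. A walk is
identified with its reverse and may have no edges. The \emph{value} of $F$ is its total
weight. We write $\load_F(r)$ for the weight of the walks through $r$, counted with
multiplicity. The \emph{congestion} is
\[
\cng(F)=\max\Big\{\max_{r\in R}\frac{\load_F(r)}{u_r},\
\frac{\langle w,\load_F\rangle}{B}\Big\}.
\]
It is a monotone, homogeneous, and convex function of the load.

\medskip\noindent\textbf{Demands.}
A \emph{demand} $D$ is a list of commodities $(s_i,t_i,d_i)$ for $i\in[k]$, with
$d_i>0$. A flow \emph{routes} $D$ if it is a sum of flows $F_i$, where $F_i$ has value
$d_i$ and its walks join $s_i$ and $t_i$. We denote by $\OPT$ the least congestion of
such a flow, so the maximum concurrent flow has value $1/\OPT$. We denote by $\MAX$ the
value of the maximum non-concurrent flow. This is the largest value of a flow of
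congestion at most $1$ in which every walk joins some pair $s_i,t_i$.

In the input to a flow problem we assume that $s_i\ne t_i$, that $2\le k\le n^2$, and
that all numbers are polynomially bounded integers. We use $N\ge2$ for an upper bound on
the number of distinct sources. For an input instance we take $N=\min\{k,n\}$.

\medskip\noindent\textbf{Fractional Multicuts.}
Given lengths $\ell\in\mathbb{R}_{\ge0}^R$, the length of a walk is the sum of the
lengths of its resources. Define
\[
\price(\ell)=\max\{\langle\ell,f\rangle:0\le f\le u,\ \langle w,f\rangle\le B\}.
\]
The price is subadditive, and it equals $\langle u,\ell\rangle$ if there are no costs. We
call $\ell$ a \emph{fractional multicut} if $\dist_\ell(s_i,t_i)\ge1$ for all $i$. In
that case $\MAX\le\price(\ell)$.

\subsection{Algorithms for Few Commodities}

\begin{theorem}[Sherman~\cite{She17}]\label{thm:sherman}
Given a plain network and $K$ demand vectors in $\mathbb{R}^V$, each summing to zero, one
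can compute in time $\tO(mK)$, with high probability, $K$ flows that route these vectors
with total congestion at most twice the optimum.
\end{theorem}

\begin{theorem}[Chen et al.~\cite{CKL}]\label{thm:mincost}
In a directed graph with $m$ arcs and polynomially bounded integer demands, capacities,
and costs, a minimum-cost flow can be computed in time $m^{1+o(1)}$ with high
probability.
\end{theorem}

An optimal dual solution then follows from one shortest-path computation in the residual
graph, which takes nearly linear time~\cite{BNW}.

\begin{theorem}[\cite{ST}; see also Lemma 3.7 of~\cite{She09}]\label{thm:decomp}
Given a single-commodity flow on $m$ arcs, one can cancel its cycles and list the
endpoints and weights of a decomposition into at most $m$ paths in time $O(m\log m)$.
\end{theorem}

Any one of these paths can be written out by repeating the computation.

\section{Marking, Promoting, and Copying}

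This section collects three elementary facts about random processes. They involve no
graphs.

\begin{lemma}[Marking]\label{lem:mark}
Take $p\ge3$ distinct tickets and mark each independently with probability $3/p$. Pick a
uniformly random marked ticket, or a uniformly random ticket if none is marked. Then the
pick is uniform among all $p$ tickets, and it is marked with probability at least $0.95$.
\end{lemma}
\begin{proof}
The experiment is invariant under permutations of the tickets. No ticket is marked with
probability $(1-3/p)^p\le e^{-3}<0.05$.
\end{proof}

\begin{lemma}[Promoting]\label{lem:promote}
Let $\beta=\max\{e,N^{1/h}\}$. Let $Y$ be the maximum of at most $N$ binomial variables,
each with $b$ trials and success probability $\theta\le1/(20\beta)$. Then
$\E[Y]\le h+b/20$.
\end{lemma}
\begin{proof}
By Jensen's inequality, and bounding the maximum by the sum,
\[
\beta^{\E[Y]}\le\E[\beta^Y]\le N(1+\theta\beta)^b\le\beta^he^{b/20}\le\beta^{h+b/20}.
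\qedhere
\]
\end{proof}

\begin{lemma}[Copying]\label{lem:copy}
Let $\cF_0\subseteq\cF_1\subseteq\cdots$ be a filtration. For $a\ge1$ let
$\pa_a:[k]\to[k]$ be an $\cF_a$-measurable random map such that
\begin{equation}\label{eq:fair}
\sum_i d_i\Pr[\pa_a(i)=j\mid\cF_{a-1}]=d_j\qquad\text{for all }j.
\end{equation}
For $c\le a$ put $\anc_{a,c}=\pa_{c+1}\circ\cdots\circ\pa_a$, which is the identity if
$c=a$. Then every $\cF_c$-measurable random function $\varphi:[k]\to[0,1]$ satisfies
\[
\E\Big[\sum_i d_i\,\varphi(\anc_{a,c}(i))\Big]=\E\Big[\sum_j d_j\,\varphi(j)\Big].
\]
\end{lemma}
\begin{proof}
For $a>c$, the function $\psi=\varphi\circ\anc_{a-1,c}$ is $\cF_{a-1}$-measurable, and
$\varphi\circ\anc_{a,c}=\psi\circ\pa_a$. By~\eqref{eq:fair},
$\E[\sum_id_i\psi(\pa_a(i))\mid\cF_{a-1}]=\sum_jd_j\psi(j)$. The claim follows by
induction on $a$.
\end{proof}

\section{The Cut-Matching Game for Multi-Commodity Flows}

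The game is played on a demand $D$ in a graph $G$. A move of the cut player is a
\emph{coloring} $\chi$ of the commodities. Each color class $I$ stands for the cut
between its sources and its sinks.

A \emph{link} for $\chi$ is a triple $(i,j,P)$, where $\chi(i)=\chi(j)$ and $P$ is a walk
of at most $n$ edges that joins $s_i$ and $t_j$. The matching player answers with a
\emph{matching}, that is, a non-negative weighting $M$ of the links such that
\begin{equation}\label{eq:marginals}
\sum_{j,P}M(i,j,P)=d_i\ \text{ for all }i,\qquad
\sum_{i,P}M(i,j,P)=d_j\ \text{ for all }j.
\end{equation}
We also regard $M$ as a flow, with $M(P)=\sum_{i,j}M(i,j,P)$. The matching player may be
randomized. It may see everything except the future coins of the cut player.

Let $\OPT(\chi)$ be the least congestion of a matching for $\chi$. An optimal flow for
$D$ along simple paths is a matching that uses only links with $i=j$. Hence
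\begin{equation}\label{eq:relax}
\OPT(\chi)\le\OPT\qquad\text{for every coloring }\chi.
\end{equation}
The cut player wants to use few colors and still force answers from which $D$ can be
routed. As in~\cite{HHG}, a batch of simultaneous moves is called an \emph{iteration}.

\subsection{Warm-up}

Suppose that all demands are $1$. Random colorings alone do not work. Let $G$ consist of
two well-connected halves joined by one edge, with half of the commodities crossing in
each direction. With $K$ random colors, opposite commodities cancel, and only about
$\sqrt{kK}$ units cross the edge. The cut player has to learn which terminals belong
together.

To this end, give one end of each commodity a \emph{label}. This is a vertex to which that
end already has a walk. Color the commodities by hashing their labels. The other end of
commodity $i$ is now matched to the labeled end of some commodity $j$. If $j$ has the
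same label as $i$, then both ends of $i$ have walks to the same vertex, and we have found
a route for $i$. Otherwise $i$ has been offered a different label.

Repeat this with $p$ hash functions. Two labels rarely collide, so a commodity that is
seldom offered its own label is offered many different ones. If we mark about a $1/p$
fraction of the labels, then such a commodity can switch to a marked label. No label is
marked much more than $\log k/\log p$ times, so switching cannot go on for long.

The routes found in this way have very high congestion, since many of them pass through
the few labels that survive. However, a label survives only with small probability. We
will arrange that each commodity accepts a \emph{uniformly random} offer. Each labeled end
is then copied once on average, so by Lemma~\ref{lem:copy} it has one descendant on
average at every later time. The average of the routes over all runs of the game therefore
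has low congestion.

Two details remain. A label can be offered several times, which we handle with numbered
tickets. A commodity must also not lose progress when it switches, which we ensure by
making the progress of a label part of its color.

\subsection{The General Cut-Strategy}

Fix an integer $1\le h\le\lceil\ln N\rceil$. Let $b=2h$ and $\beta=\max\{e,N^{1/h}\}$, and
let $p$ be the smallest prime with $p\ge60h\beta$. The set of labels is
$Z=\{s_1,\dots,s_k\}$. Since $|Z|\le N\le p^h$, we can give each $x\in Z$ its own
polynomial $f_x$ over $\Fp$ of degree less than $h$. We order $\Fp$ arbitrarily.

The labeled end of a commodity alternates. Let $v_a(i)=s_i$ for even $a$ and $v_a(i)=t_i$
for odd $a$. In odd iterations we swap the first two coordinates of every link. Thus, in
every iteration $a$, the walk of a link $(i,j,P)$ joins $v_a(i)$ and $v_{a-1}(j)$, and
\eqref{eq:marginals} holds.

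\begin{algorithm}[ht]
\caption{Cut-Strategy}\label{alg:cut}
\begin{algorithmic}[1]
\State $z_0(i)\gets s_i$ for all $i\in[k]$, and $\rk_0(x)\gets0$ for all $x\in Z$
  \Comment{labels and ranks}
\For{$a=1,\dots,b$}
  \For{$q\in\Fp$}
    \State $\chi_{a,q}(i)\gets(\rk_{a-1}(x),f_x(q))$, where $x=z_{a-1}(i)$, for all $i$
    \State $M_{a,q}\gets\mathrm{MatchingPlayer}(\chi_{a,q})$
  \EndFor
  \For{$i\in[k]$ and $q\in\Fp$ in order} \Comment{offers}
    \State draw a link $(i,j,P)$ with probability $M_{a,q}(i,j,P)/d_i$;
      it \emph{offers} the label $x=z_{a-1}(j)$
    \State give it the ticket $(x,l)$ if it is the $l$-th offer of $x$ to $i$ in this
      iteration
  \EndFor
  \State mark each ticket in $Z\times[p]$ independently with probability $3/p$
    \Comment{shared by all $i$}
  \For{$i\in[k]$}
    \State pick a uniformly random offer to $i$ with a marked ticket
    \State if there is none, pick a uniformly random offer to $i$
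    \State for the picked link $(i,j,P)$, set $\pa_a(i)\gets j$, $P_a(i)\gets P$,
      $z_a(i)\gets z_{a-1}(j)$
  \EndFor
  \For{$x\in Z$} \Comment{promotions}
    \State $\rk_a(x)\gets\rk_{a-1}(x)+
      \mathbf{1}[\text{some ticket $(x,l)$ with $l<h$ is marked}]$
  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

The strategy is given in Algorithm~\ref{alg:cut}. Write $M_a=\frac1p\sum_qM_{a,q}$. The
\emph{expected matching} is the flow
\[
\overline M(P)=\sum_{a=1}^b\omega_a\,\E[M_a(P)],\qquad\text{where }
\omega_a=\frac{2(b-a)+1}{b^2}.
\]
The weights $\omega_a$ sum to one, so $\overline M$ is a convex combination of answers of
the matching player.

\begin{theorem}[Main Result]\label{thm:main}
Let Algorithm~\ref{alg:cut} play against any matching player. Then $D$ is routed by a flow
$F$ whose walks are concatenations of walks of $\overline M$, called pieces, such that
\begin{itemize}
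\item every walk of $F$ has at most $4h-1$ pieces, and \hfill{\small(hop-length)}
\item every walk $P$ is used as a piece with total weight at most $5h\,\overline M(P)$.
  \hfill{\small(congestion)}
\end{itemize}
In particular, $\load_F\le5h\,\load_{\overline M}$. The strategy has $2h$ iterations and
presents $K=bp=O(h^2N^{1/h})$ colorings, each with at most $K$ colors. Apart from reading
the answers, it takes time $\tO(kN^{1/h})$.
\end{theorem}

\begin{theorem}[Concurrent Flow]\label{thm:flow}
In a plain network one can compute, with high probability and in time
$\tO((m+k)N^{2/h})$, a number between $\OPT/(20h)$ and $\OPT$. There is also a fixed flow
$F=\sum_iF_i$ that routes $D$ with congestion at most $10h\cdot\OPT$ and has the following
property. Given $i$, one can sample a walk from $F_i/d_i$ in the same time, up to inverse
polynomial error in total variation.
\end{theorem}

The two rows of the table in Section~\ref{sec:results} follow by taking
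$h=\lceil2/\eps\rceil$ and $h=\lceil\ln N/\ln\ln n\rceil$. If this exceeds
$\lceil\ln N\rceil$, take $h=\lceil\ln N\rceil$ instead, for which $N^{2/h}\le e^2$.

\begin{theorem}[Costs, Vertex Capacities, and Multicuts]\label{thm:general}
In a general network one can compute the following, with high probability and in time
$(m+k)^{1+o(1)}N^{3/h}$:
\begin{enumerate}
\item a number between $\OPT/(120h)$ and $\OPT$, and a sampler as in
  Theorem~\ref{thm:flow} for a flow of congestion at most $60h\cdot\OPT$;
\item a number between $\MAX$ and $960h\cdot\MAX$, and a fractional multicut whose price is
  at most this number.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality]\label{thm:lower}
For infinitely many $k$ and every $2\le K\le k$, there is a plain network with $k$
commodities in which every coloring $\chi$ with $K$ colors satisfies
$\OPT(\chi)\le O(\log K/\log k)\cdot\OPT$. This remains true if the source and sink of any
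commodities may be exchanged.
\end{theorem}

For $h\le\log k/\log\log k$, our strategy has $\log K=O(\log k/h)$. In this range, the
congestion $5h$ is therefore optimal up to a constant for the number of colors used.

Finally, we state what the strategy gives in the game of~\cite{HHG}. There a cut is a pair
of disjoint vertex sets of equal size, and an answer is a perfect matching between them. In
a \emph{unit-demand}, every vertex sends at most one unit and receives at most one unit.

\begin{corollary}[Constant-Hop Expanders in Expectation]\label{cor:expander}
On $n$ vertices there is a randomized cut-strategy with $2h$ iterations and
$O(h^4n^{2/h})$ cuts that has the following property against every matching player. Give
capacity $\omega_a/p$ to each edge returned in iteration $a$. Then the expected graph has
weighted degree at most $2$, and it routes every unit-demand along $(8h-2)$-hop paths with
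congestion $10h$.
\end{corollary}

\section{Proofs and Analysis}

Section~\ref{sec:progress} shows that every commodity finds many routes.
Section~\ref{sec:load} computes the expected load of these routes. We combine the two in
Section~\ref{sec:mainproof} and derive the flow algorithm in Section~\ref{sec:flowproof}.
Theorems~\ref{thm:general} and~\ref{thm:lower} are proved in Appendices~\ref{app:general}
and~\ref{app:lower}.

Let $\cF_a$ be the history of both players up to the end of iteration $a$.

\subsection{Progress of a Commodity}\label{sec:progress}

Commodity $i$ \emph{meets} in iteration $a$ if $z_a(i)=z_{a-1}(i)$. Let $\sigma_i$ be the
expected number of iterations in which $i$ meets.

\begin{lemma}\label{lem:progress}
For every commodity $i$ we have $\sigma_i\ge0.8h$.
\end{lemma}
\begin{proof}
Put $\rho_a=\rk_a(z_a(i))$, so that $\rho_0=0$. Fix an iteration $a$, and let
$y=z_{a-1}(i)$ and $x=z_a(i)$. A link joins two commodities of the same color, so
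$\rk_{a-1}(x)=\rk_{a-1}(y)$. Ranks never decrease, and hence $\rho_a\ge\rho_{a-1}$.

Suppose that $i$ picks a marked ticket $(x,l)$ and does not meet, so that $x\ne y$. The
coloring $\chi_{a,q}$ can lead to an offer of $x$ to $i$ only if $f_x(q)=f_y(q)$. Distinct
polynomials of degree less than $h$ agree at fewer than $h$ points, so $l<h$. Thus $x$ is
promoted, and $\rho_a=\rho_{a-1}+1$. Summing over the iterations,
\[
\#\{a:i\text{ picks a marked ticket}\}\le\#\{a:i\text{ meets}\}+\max_{x\in Z}\rk_b(x).
\]
In each iteration, the $p$ tickets of $i$ are distinct and are fixed before the marks are
drawn. By Lemma~\ref{lem:mark}, the left side has expectation at least $0.95b$.

Ranks depend only on the marks. Each $\rk_b(x)$ is binomial with $b$ trials and success
probability at most $3h/p\le1/(20\beta)$. By Lemma~\ref{lem:promote},
\[
\sigma_i\ge0.95b-(h+0.05b)=0.8h.\qedhere
\]
\end{proof}

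\subsection{Expected Load}\label{sec:load}

\begin{lemma}\label{lem:fair}
Condition on $\cF_{a-1}$ and on the answers in iteration $a$. Then commodity $i$ picks the
link $(i,j,P)$ with probability $M_a(i,j,P)/d_i$. Consequently, the maps $\pa_a$
satisfy~\eqref{eq:fair}.
\end{lemma}
\begin{proof}
Condition further on all offers. By Lemma~\ref{lem:mark}, the index $q$ of the offer that
$i$ picks is uniform in $\Fp$. It is therefore independent of the offers. The offer with
index $q$ has distribution $M_{a,q}(i,\cdot,\cdot)/d_i$, and averaging over $q$ proves the
first claim.

Multiply by $d_i$ and sum over $i$ and $P$. The result is $\sum_{i,P}M_a(i,j,P)$, which
equals $d_j$ by~\eqref{eq:marginals}. Averaging over the answers gives~\eqref{eq:fair}.
\end{proof}

Let $W_0(i)$ be the walk at $s_i$ with no pieces. For $a\ge1$, let $W_a(i)$ be the piece
$P_a(i)$ followed by $W_{a-1}(\pa_a(i))$. By induction, $W_a(i)$ leads from $v_a(i)$ to
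$z_a(i)$, and its pieces are $P_c(\anc_{a,c}(i))$ for $c=a,\dots,1$. Let $U_a(P)$ be the
expected value of
\[
\sum_id_i\cdot\#\{\text{occurrences of $P$ as a piece of }W_a(i)\}.
\]

\begin{lemma}\label{lem:load}
For every $0\le a\le b$ and every walk $P$ we have $U_a(P)=\sum_{c=1}^a\E[M_c(P)]$.
\end{lemma}
\begin{proof}
Fix $1\le c\le a$. The function $\varphi(j)=\mathbf{1}[P_c(j)=P]$ is $\cF_c$-measurable.
Hence
\[
\E\Big[\sum_id_i\,\varphi(\anc_{a,c}(i))\Big]=\E\Big[\sum_jd_j\,\varphi(j)\Big]=\E[M_c(P)],
\]
where the first equality uses Lemma~\ref{lem:copy} and the second uses
Lemma~\ref{lem:fair}. Now sum over $c$.
\end{proof}

The picks of different commodities are strongly correlated, but both lemmas use only their
marginal distributions.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

\begin{proof}
\textbf{The Flow.}
Suppose that $i$ meets in iteration $a$. Then $W_a(i)$ and $W_{a-1}(i)$ end at the same
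vertex, and they start at the two ends of commodity $i$. Together they form a walk $Q_a(i)$
between $s_i$ and $t_i$, which we record with its list of pieces. Define
\[
F_i(Q)=\frac{d_i}{\sigma_i}\sum_{a=1}^b
\Pr[\,i\text{ meets in iteration $a$ and }Q_a(i)=Q\,].
\]
The value of $F_i$ is exactly $d_i$, so $F=\sum_iF_i$ routes $D$.

\textbf{Hop-Length.}
The walk $Q_a(i)$ has $2a-1\le4h-1$ pieces.

\textbf{Congestion.}
We can only overestimate the use of a piece $P$ by counting $W_a(i)$ and $W_{a-1}(i)$ in
every iteration, whether or not $i$ meets. By Lemmas~\ref{lem:progress} and~\ref{lem:load},
the total weight with which $P$ is used is therefore at most
\[
\frac1{0.8h}\sum_{a=1}^b\big(U_a(P)+U_{a-1}(P)\big)
=\frac1{0.8h}\sum_{c=1}^b\big(2(b-c)+1\big)\E[M_c(P)]
=\frac{b^2}{0.8h}\,\overline M(P)=5h\,\overline M(P).
\]

\textbf{Number of Colorings and Time.}
There are $bp$ colorings, and all colors lie in $\{0,\dots,b-1\}\times\Fp$. By Bertrand's
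postulate, $p=O(hN^{1/h})$. An iteration evaluates at most $kp$ polynomials, draws $kp$
links, and flips at most $kp$ coins for the marks. Since $h=O(\log n)$, the total time is
$\tO(kN^{1/h})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expander}]
Identify the vertices with $\mathbb{Z}_n$ and let $G$ be complete. Draw a uniformly random
shift $\tau$, and run Algorithm~\ref{alg:cut} on the commodities $(i,i+\tau,1)$. For a color
class with sources $S$ and sinks $T$, match each vertex of $S\cap T$ to itself and play the
cut $(S\setminus T,T\setminus S)$. This uses at most $K^2$ cuts. The answer to each coloring
has degree at most $2$, and so does any convex combination of answers.

Apply Theorem~\ref{thm:main} for each $\tau$ and average. The expected graph routes $1/n$
units between every ordered pair of vertices with $4h-1$ hops and congestion $5h$. To route
a unit-demand, send each commodity through a uniformly random intermediate vertex~\cite{VB}.
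This asks for at most $2/n$ units between each ordered pair.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flow}}\label{sec:flowproof}

A matching player is \emph{$C$-approximate} if it reports, with each answer $M$, a number
between $\cng(M)$ and $C\cdot\OPT$.

\begin{lemma}\label{lem:value}
Against a $C$-approximate player, the flow of Theorem~\ref{thm:main} has congestion at most
$5hC\cdot\OPT$. With high probability, the largest number reported in $O(Ch\log n)$
independent runs lies between $\OPT/(10h)$ and $C\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $X$ be the largest number reported in one run. By Theorem~\ref{thm:main} and convexity,
\[
\OPT\le\cng(F)\le5h\cng(\overline M)\le5h\,\E[X]\le5hC\cdot\OPT.
\]
Let $\xi$ be the probability that $X\ge\OPT/(10h)$. Then
\[
\frac{\OPT}{5h}\le\E[X]\le\frac{\OPT}{10h}+\xi C\cdot\OPT,
\]
so $\xi\ge1/(10Ch)$. The claim follows by independence of the runs.
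\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Given a coloring, apply Theorem~\ref{thm:sherman} to the vectors
$\sum_{i\in I}d_i(\mathbf{1}_{s_i}-\mathbf{1}_{t_i})$, one for each class $I$, and report the
congestion found. Extend the flow of each class by a new leaf for each end of each of its
commodities. Theorem~\ref{thm:decomp} then turns this flow into links. The time per coloring
is $\tO(mK+k)$.

By~\eqref{eq:relax}, this player is $2$-approximate unless a call to
Theorem~\ref{thm:sherman} fails. For the analysis, replace the output of a failed call by an
optimal one. The resulting player is $2$-approximate, and with high probability it agrees
with the real player in all calls. Let $F$ be its flow from Theorem~\ref{thm:main}.

We output half of the largest number reported in $O(h\log n)$ runs. Lemma~\ref{lem:value}
gives the bounds on this output and on $\cng(F)$. The time is
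$\tO(mK^2+kK)=\tO((m+k)N^{2/h})$.

To sample a walk for commodity $i$, run the game and draw $a\in[b]$ uniformly. If $i$ meets
in iteration $a$, write out the pieces of $Q_a(i)$. Otherwise start again. An attempt
succeeds with probability $\sigma_i/b\ge0.4$, so $O(\log n)$ attempts suffice with high
probability. Conditioned on success, the walk has distribution $F_i/d_i$.
\end{proof}

\appendix

\section{Costs, Vertex Capacities, and Multicuts}\label{app:general}

This appendix proves Theorem~\ref{thm:general}. The two uses of multiplicative weights are
standard~\cite{PST,GK}, and we include their short proofs. Failed calls to
Theorem~\ref{thm:mincost} are treated as in Section~\ref{sec:flowproof}.

\subsection{A Matching Player for General Networks}

A \emph{partial matching} satisfies~\eqref{eq:marginals} with ``$\le$'' in place of ``$=$''.
Its \emph{deficit} is $\sum_id_i$ minus its total weight. In the next lemma, the $d_i$ and
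any finite $\mu$ are polynomially bounded rationals with a common polynomially bounded
denominator.

\begin{lemma}\label{lem:solver}
Given a coloring with $K$ colors and a penalty $\mu\in(0,\infty]$, one can find one of the
following in time $K^2(m+k)^{1+o(1)}$:
\begin{enumerate}
\item a partial matching with congestion at most $6$ and deficit at most $3/\mu$;
\item for $\mu=\infty$, the correct assertion that $\OPT>1$;
\item for $\mu<\infty$, a \emph{certificate}, which consists of lengths $\ell'\ge0$ and a
  vector $g$ such that
  \[
  0\le g_i\le\min\{\mu,\dist_{\ell'}(s_i,t_i)\}\ \text{ for all }i,\qquad
  \langle d,g\rangle\ge\max\{3,\price(\ell')\}.
  \]
\end{enumerate}
\end{lemma}
\begin{proof}
Keep a weight for each resource, initially $1$, and let $y$ be these weights normalized to
sum to one. Perform $J=\lceil K\ln|R|\rceil$ steps as follows.

Let $\ell_r$ be $y_r/u_r+w_r/B$, rounded up to a multiple of $1/\sum_{r'}u_{r'}$. The two
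terms and the rounding each contribute at most $1$ to the price, so $\price(\ell)\le3$. For
each class $I$, find a partial matching $M_I$ on $I$ with $\load_{M_I}\le u$ that minimizes
\begin{equation}\label{eq:lp}
\langle\ell,\load_{M_I}\rangle+\mu\cdot(\text{deficit of $M_I$ on }I).
\end{equation}
This is one minimum-cost flow problem. Each resource $r$ becomes an arc of capacity $u_r$
and cost $\ell_r$. The head of this arc is joined to the tails of the arcs of all incident
resources. Source and sink arcs have capacities $d_i$, and a return arc has cost $-\mu$. For
$\mu=\infty$ we instead require deficit zero, and the minimum is $\infty$ if this is
infeasible. Let $\Lambda$ be the sum of the minima over all classes.

\textbf{All Steps Have $\Lambda\le3$.}
In each step put $\xi_r=\sum_I\load_{M_I}(r)/(Ku_r)\in[0,1]$, and multiply the weight of $r$
by $1+\xi_r$. We have $\langle y,\xi\rangle\le3/K$, so the total weight ends at most at
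$|R|e^{3J/K}\le e^{4J/K}$. The weight of $r$ ends at least at $2^{\sum\xi_r}$, where the sum
is over the steps. The average of $\sum_IM_I$ over the steps therefore has load at most
$4u_r/\ln2<6u_r$ on $r$. By~\eqref{eq:lp}, its cost is at most $3B$ and its deficit is at
most $3/\mu$. We list its links by Theorem~\ref{thm:decomp}. This is the first outcome.

\textbf{Some Step Has $\Lambda>3$.}
We stop at this step. If $\OPT\le1$, then splitting an optimal flow by classes would show
$\Lambda\le\price(\ell)\le3$. This settles the case $\mu=\infty$.

For finite $\mu$, the dual of~\eqref{eq:lp} maximizes
$\sum_{i\in I}d_i(\mu-\alpha_i-\alpha_i')-\langle u,\zeta^I\rangle$ over
$\alpha,\alpha',\zeta^I\ge0$, subject to
\[
\mu-\alpha_i-\alpha_j'\le\dist_{\ell+\zeta^I}(s_i,t_j)\qquad\text{for all }i,j\in I.
\]
The variables are the multipliers of the capacities in the minimum-cost flow problem. Take
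optimal solutions, and set
\[
g_i=\max\{0,\mu-\alpha_i-\alpha_i'\},\qquad\ell'=\ell+\sum_I\zeta^I,\qquad
Y=\sum_I\langle u,\zeta^I\rangle.
\]
The constraints with $j=i$ give the required bounds on $g_i$. Strong duality gives
$\langle d,g\rangle\ge\Lambda+Y>3+Y$, and subadditivity gives $\price(\ell')\le3+Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}, Part 1]
Given a coloring, apply Lemma~\ref{lem:solver} with $\mu=\infty$ to the demands
$d_i/\lambda$. Here $\lambda$ runs through increasing powers of two, starting just below
$1/\max_ru_r\le\OPT$. A matching is found at the latest when $\lambda\ge\OPT$. The first
success therefore takes $O(\log n)$ trials and has $\lambda\le2\,\OPT$. Scale this matching
by $\lambda$ and report $6\lambda$.

This player is $12$-approximate. Apply Lemma~\ref{lem:value} and output one twelfth of the
largest reported number. The sampler is unchanged. The total time is
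$K^3(m+k)^{1+o(1)}=(m+k)^{1+o(1)}N^{3/h}$.
\end{proof}

\subsection{Non-Concurrent Flows and Multicuts}

Fix a guess $\nu>0$, and put $\delta=1/(40h)$ and $\mu=3/(\delta\nu)$. Given demands $d_i$,
a \emph{trial} runs Algorithm~\ref{alg:cut} on the commodities with $d_i>0$ and answers each
coloring by Lemma~\ref{lem:solver}. If the lemma returns a certificate, then the trial stops
and outputs it. Otherwise we complete the partial matching greedily within each class. This
adds $O(k)$ \emph{fake} links of total weight at most $\delta\nu$. Formally, their walks are
new edges or loops added to $G$. Theorem~\ref{thm:main} applies in the enlarged graph, since
it does not depend on capacities.

\begin{lemma}\label{lem:trial}
If $\nu/2\le\sum_id_i\le\nu$ and $\nu>120h\cdot\MAX$, then a trial outputs a certificate with
probability greater than $\delta$.
\end{lemma}
\begin{proof}
Suppose not. For the analysis, continue a stopped trial with answers that are entirely fake.
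Every answer then has expected fake weight at most $\delta\nu+\delta\nu$. Hence the fake part
of $\overline M$ has weight at most $2\delta\nu$. By convexity, its real part has congestion
at most $6$.

Take the flow of Theorem~\ref{thm:main} and delete every walk that has a fake piece. This
removes weight at most $5h\cdot2\delta\nu=\nu/4$. What remains is a flow in $G$ of value at
least $\nu/4$ and congestion at most $30h$. Thus $\MAX\ge\nu/(120h)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}, Part 2]
Keep a weight for each commodity, initially $1$, and let $\pi$ be these weights normalized to
sum to one. Perform $\lceil4\ln k/\delta\rceil$ rounds as follows.

Let $d_i$ be $\nu\pi_i$, rounded down to a multiple of $\nu/(2k)$. Then
$\nu/2\le\sum_id_i\le\nu$. Run $O(h\log n)$ independent trials, and abandon the guess $\nu$
if none of them outputs a certificate. Otherwise take a certificate $(\ell',g)$, put
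$\gamma=g/\mu\in[0,1]^k$, and multiply the weight of $i$ by $1-\gamma_i/2$. Here $g_i=0$ for
commodities with $d_i=0$. By Lemma~\ref{lem:trial}, with high probability a guess
$\nu>120h\cdot\MAX$ is not abandoned.

Suppose that all rounds are completed. Let $L$, $\Gamma_i$, and $\Sigma$ be the sums over the
rounds of $\ell'$, $\gamma_i$, and $\langle\pi,\gamma\rangle$, respectively. In every round,
\[
\nu\mu\langle\pi,\gamma\rangle\ge\langle d,g\rangle\ge\max\{3,\price(\ell')\}.
\]
Since $3/(\nu\mu)=\delta$, we get $\Sigma\ge4\ln k$ and $\price(L)\le\nu\mu\Sigma$.

The final weight of $i$ is at least $2^{-\Gamma_i}$, and the final total weight is at most
$ke^{-\Sigma/2}$. Hence $\Gamma_i\ge\Sigma/2-\ln k\ge\Sigma/4$, and
$\dist_L(s_i,t_i)\ge\mu\Gamma_i\ge\mu\Sigma/4$. It follows that $4L/(\mu\Sigma)$ is a
fractional multicut of price at most $4\nu$. In particular, $\MAX\le4\nu$.

Since $\MAX$ lies between $1/\poly(n)$ and $\poly(n)$, it suffices to try $O(\log n)$ powers
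of two as guesses. Take the smallest $\nu$ that is not abandoned, and output $4\nu$ with its
multicut. With high probability, $\nu\le240h\cdot\MAX$. There are polylogarithmically many
trials in total, and each takes time $K^3(m+k)^{1+o(1)}$.
\end{proof}

\section{A Lower Bound for Merging Commodities}\label{app:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take a regular graph of constant degree on $n=2k$ vertices whose nontrivial normalized
eigenvalues are bounded away from $1$ in absolute value~\cite{HLW}. A power of it with
exponent $O(\log K)$ is a $\Delta$-regular multigraph $G$ with $\Delta=K^{O(1)}$ whose
nontrivial normalized eigenvalues have absolute value at most $1/(4\sqrt K)$. Give every edge
capacity $1$.

Let $A\subseteq S\subseteq V$ with $|S|\le\min\{n/2,K|A|\}$. By the expander mixing lemma, the
number of edges between $A$ and $V\setminus S$ satisfies
\begin{equation}\label{eq:mixing}
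e(A,V\setminus S)\ge\Delta|A|-\frac{\Delta|A||S|}{n}-\frac{\Delta\sqrt{|A||S|}}{4\sqrt K}
\ge\frac{\Delta|A|}4.
\end{equation}

\textbf{The Demand.}
Let $L$ be the largest integer with $\Delta^L\le k$. If $L=0$, then $\log k=O(\log K)$, and
the claim follows from~\eqref{eq:relax} for any demand. Otherwise
$L=\Omega(\log k/\log K)$. At most $\Delta^L\le n/2$ vertices are at distance less than $L$
from any given vertex. By Dirac's theorem, the pairs at distance at least $L$ contain a
Hamiltonian cycle, and hence a perfect matching. Take its $k$ pairs as commodities with demand
$1$. There are at most $k\Delta$ edges other than loops, so $\OPT\ge L/\Delta$.

\textbf{Routing a Merged Instance.}
Fix a coloring with $K$ colors, and let $T_I$ be the set of terminals of class $I$. On each
edge $e$, reserve for class $I$ the capacity
\[
\frac4\Delta\Big(\frac1K+\mathbf{1}[e\text{ has an endpoint in }T_I]\Big).
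\]
The sets $T_I$ are disjoint, so the reservations on an edge sum to at most $12/\Delta$.

Consider a set $S$ with $|S|\le n/2$, and put $A=S\cap T_I$. However the commodities are
oriented, the net demand of class $I$ across this cut is at most $|A|$. If $|S|\le K|A|$, then
by~\eqref{eq:mixing} the second term reserves at least $|A|$ across the cut. Otherwise, apply
\eqref{eq:mixing} with $S$ in place of $A$. The first term then reserves at least
$|S|/K\ge|A|$.

By the max-flow min-cut theorem, every class can be routed within its reservation. Therefore
$\OPT(\chi)\le12/\Delta\le12\,\OPT/L$.
\end{proof}

\section{Overview of Parameters}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Parameter & Description & Where it is used\\
\hline\hline
$N=\min\{k,n\}$ & bound on the number of labels & Lemma~\ref{lem:promote}\\
$1\le h\le\lceil\ln N\rceil$ & trade-off parameter & Theorem~\ref{thm:main}\\
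$\beta=\max\{e,N^{1/h}\}$ & base of the bound on ranks & Lemma~\ref{lem:promote}\\
$p\ge60h\beta$, prime & colorings per iteration & Lemma~\ref{lem:progress}\\
$b=2h$ & number of iterations & Lemma~\ref{lem:progress}\\
$K=bp$ & number of colorings, and of colors & Theorem~\ref{thm:main}\\
$\delta=1/(40h)$ & tolerated fraction of fake links & Lemma~\ref{lem:trial}\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}\small

\bibitem{ALLS} A. Anand, E. Lee, Y. Long, T. Saranurak. Local important separators with
applications to unbreakable decomposition and multicut. arXiv:2610.39030, 2026.

\bibitem{BS} S. Baswana, S. Sen. A simple and linear time randomized algorithm for computing
sparse spanners in weighted graphs. \emph{Random Structures \& Algorithms}, 2007.

\bibitem{BNW} A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source
shortest paths in near-linear time. FOCS 2022.

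\bibitem{Bro} A. Broder. On the resemblance and containment of documents. Compression and
Complexity of Sequences, 1997.

\bibitem{CGS} L. Chen, A. Graur, A. Sidford. Accelerated approximate optimization of
multi-commodity flows on directed graphs. arXiv:2503.24373, 2025.

\bibitem{CKL} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum
flow and minimum-cost flow in almost-linear time. FOCS 2022.

\bibitem{Chu} J. Chuzhoy. A distanced matching game, decremental APSP in expanders, and faster
deterministic algorithms for graph cut problems. SODA 2023.

\bibitem{GK} N. Garg, J. K\"onemann. Faster and simpler algorithms for multicommodity flow and
other fractional packing problems. \emph{SIAM J. Comput.}, 2007.

\bibitem{HHLRS} B. Haeupler, D. E. Hershkowitz, J. Li, A. Roeyskoe, T. Saranurak. Low-step
multi-commodity flow emulators. STOC 2024. arXiv:2406.14384.

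\bibitem{HHT} B. Haeupler, D. E. Hershkowitz, Z. Tan. New structures and algorithms for
length-constrained expander decompositions. FOCS 2024. arXiv:2404.13446.

\bibitem{HHG} B. Haeupler \textcircled{r} J. Huebotter \textcircled{r} M. Ghaffari. A
cut-matching game for constant-hop expanders. SODA 2025.

\bibitem{HJLSW} B. Haeupler, Y. Jiang, Y. Long, T. Saranurak, S. Wang. Parallel
$(1+\eps)$-approximate multi-commodity mincost flow in almost optimal depth and work.
arXiv:2510.20456, 2025.

\bibitem{HRG} B. Haeupler \textcircled{r} H. R\"acke \textcircled{r} M. Ghaffari.
Hop-constrained expander decompositions, oblivious routing, and distributed universal
optimality. STOC 2022.

\bibitem{HL} R. Holley, T. Liggett. Ergodic theorems for weakly interacting infinite systems and
the voter model. \emph{Annals of Probability}, 1975.

\bibitem{HLW} S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications.
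\emph{Bull. AMS}, 2006.

\bibitem{KKOV} R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the
sparsest cut problem. Technical report, UC Berkeley, 2007.

\bibitem{KRV} R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity
flows. \emph{J. ACM}, 2009.

\bibitem{KT} J. Kleinberg, \'E. Tardos. Approximation algorithms for classification problems
with pairwise relationships. \emph{J. ACM}, 2002.

\bibitem{LR} T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in
designing approximation algorithms. \emph{J. ACM}, 1999.

\bibitem{Mat} J. Matou\v{s}ek. On the distortion required for embedding finite metric spaces
into normed spaces. \emph{Israel J. Math.}, 1996.

\bibitem{OSVV} L. Orecchia, L. Schulman, U. Vazirani, N. Vishnoi. On partitioning graphs via
single commodity flows. STOC 2008.

\bibitem{Peng} R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$
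time. SODA 2016.

\bibitem{PST} S. Plotkin, D. Shmoys, \'E. Tardos. Fast approximation algorithms for fractional
packing and covering problems. \emph{Math. Oper. Res.}, 1995.

\bibitem{RST} H. R\"acke, C. Shah, H. T\"aubig. Computing cut-based hierarchical decompositions
in almost linear time. SODA 2014.

\bibitem{She09} J. Sherman. Breaking the multicommodity flow barrier for
$O(\sqrt{\log n})$-approximations to sparsest cut. FOCS 2009. arXiv:0908.1379.

\bibitem{She17} J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected
multicommodity flow. STOC 2017.

\bibitem{ST} D. Sleator, R. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst.
Sci.}, 1983.

\bibitem{SJ} J. Spalding-Jamieson. Optimal average distortion for non-expansive embeddings of
Euclidean metrics into the line. arXiv:2610.41945, 2026.

\bibitem{VB} L. Valiant, G. Brebner. Universal schemes for parallel communication. STOC 1981.

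\end{thebibliography}

\end{document}
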